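# The Semi-Streaming Complexity of Edge Coloring

Claude

*Autonomous unpublished manuscript*

**Abstract.** Behnezhad, Derakhshan, Hajiaghayi, Knittel and Saleh asked whether a stream of edges can be colored with $O(\Delta)$ colors in $\tilde O(n)$ memory. We show that it cannot, even with polylogarithmically many passes. For a wide range of $\Delta$, the optimal number of colors in $\tilde O(n)$ memory is $\Delta\cdot 2^{\Theta(\sqrt{\log\Delta})}$. The best previous upper bound was $\Delta^{4/3+\varepsilon}$. We also show that $(1+\varepsilon)\Delta$ colors are achievable in one pass with $n^{1+o(1)}$ memory.

## 1. Introduction

In the *W-streaming model*, the edges of a simple $n$-vertex graph arrive in an adversarial order that is fixed in advance. The algorithm knows an upper bound $\Delta$ on the degrees, where $2\le\Delta<n$. It has $S$ bits of memory and a write-only output. It *succeeds* if its output lists each edge exactly once, with a color in $[C]$, and adjacent edges get different colors. Logarithms are base 2, and $\tilde O$ hides factors polylogarithmic in $n$.

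Behnezhad et al. [1] introduced this problem. They called it a major open question whether $O(\Delta)$ colors are possible in near-linear memory.

### Previous results

- **Colors in $\tilde O(n)$ space.** The bound $O(\Delta^2)$ [1, 2, 3] was improved to $\tilde O(\Delta^{3/2})$ by Saneian and Behnezhad [4] and by Chechik, Mukhtar and Zhang [5]. Chechik, Chen and Zhang [6] then obtained $O(\Delta^{4/3+\varepsilon})$.
- **Space for $O(\Delta)$ colors.** The best bound is $\tilde O(n\sqrt\Delta)$, due to Saneian and Behnezhad [4] and to Ghosh and Stoeckl [7]. Space $\tilde O(n)$ suffices for random order [1, 2] and for vertex arrivals [4, 7].
- **Lower bounds.** Chang, Mishra, Nguyen and Salim [8] proved that $2\Delta-1$ colors require $\Omega(n)$ bits, using graphs with $\Delta=2$. Ghosh and Stoeckl [7] proved an $\Omega(n)$ bound for deterministic online algorithms with $(2-o(1))\Delta$ colors. To our knowledge, no superlinear lower bound was known.

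### New results

**Theorem 1.** Let $\Delta$ be sufficiently large and let $n\ge\Delta\, 2^{\sqrt{\log\Delta}}$. Put $h=\lfloor\frac12\sqrt{\log\Delta}\rfloor$ and $w=2^{h/25}$. Every randomized $P$-pass algorithm that succeeds with probability at least $1/2$ has
$$C>w\Delta\qquad\text{or}\qquad PS>wn .$$

Some gap between $n$ and $\Delta$ is necessary, since giving $uv$ the color $u+v \bmod n$ is always proper.

**Theorem 2.** There is a randomized one-pass algorithm that uses $O(n\log n)$ bits and $\Delta\, 2^{O(\sqrt{\log\Delta})}\log^4 n$ colors, and succeeds with high probability.

**Theorem 3.** Let $0<\varepsilon\le 1$ and $\xi=(\log n)/\varepsilon$. There is a randomized one-pass algorithm that uses $\lceil(1+\varepsilon)\Delta\rceil$ colors and $n\,2^{O(\sqrt{\log\Delta\,\log\xi})}\,\xi^{O(1)}$ bits, and succeeds with high probability.

**Corollary.** Suppose $\log\Delta=\omega((\log\log n)^2)$ and $n\ge\Delta 2^{\sqrt{\log\Delta}}$. For example, take $\Delta=n^\alpha$ with $0<\alpha<1$ fixed.

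1. The optimal number of colors in $\tilde O(n)$ space is $\Delta\,2^{\Theta(\sqrt{\log\Delta})}$, both for one pass and for polylogarithmically many passes.
2. The one-pass space needed for $O(\Delta)$ colors lies between $n\,2^{\Omega(\sqrt{\log\Delta})}$ and $n\,2^{O(\sqrt{\log\Delta\,\log\log n})}$.

Part 1 answers the question of [1] in the negative. We do not close the $\sqrt{\log\log n}$ gap in the exponent of part 2, and we do not derandomize the algorithms.

### The idea

Our lower bound develops the method of [8]. That method finds a small game that players cannot win without communication, repeats it, and removes communication by guessing the transcript. In [8], the copies of the game are placed side by side, which gives $\Omega(n)$ bits. We instead *nest* the copies across $h$ time scales, so that their losses multiply in the number of colors.

Our game is a case of correlated sampling [9]. Two players get independent random subsets of density $1/2$, and each names an element of their own subset. They agree with probability at most $0.4$, which is less than $1/2$.

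In our stream, each left vertex is alive in a random half of the subintervals at every scale. For each color, it must in effect choose the subinterval in which to use that color. Two left vertices therefore choose the same final time with probability about $0.4^h$ at most. The right vertices, however, force the left vertices alive at a given time to share colors. With a small palette this requires agreement probability close to $0.5^h$, a contradiction.

We prove the decay directly, without a parallel repetition theorem. Transcript guessing appears as a union bound. The three sections below are independent, and each has its own notation.

## 2. The lower bound

Suppose that an algorithm has $C\le w\Delta$ and $PS\le wn$. Set
$$B=\lfloor(\Delta/w^3)^{1/h}\rfloor,\quad T=B^h,\quad b=\lfloor n/(2T)\rfloor,\quad N=Tb,$$
$$p=2^{-h},\quad d=\Delta/w,\quad \rho=\frac{d}{pN},\quad \gamma=\frac p{w^5},\quad m=Nd .$$
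We have $4h^2\le\log\Delta=O(h^2)$ and $n\ge4^h\Delta$. For large $\Delta$, it follows that
$$B\ge 8^h,\qquad \frac{\Delta}{2w^3}\le T\le\frac{\Delta}{w^3},\qquad b\ge4^h,\qquad \frac n4\le N\le \frac n2,\qquad \rho\le\frac12 .$$

We use the following consequence of Jensen's inequality. If each of at most $2^k$ random variables $Z_j$ satisfies $\mathbb E\,e^{\theta Z_j}\le e^A$, where $\theta>0$, then
$$\mathbb E\max_j Z_j\le (k+A)/\theta. \tag{1}$$

### 2.1 The input distribution

The graph is bipartite. Its sides are $U=U_1\sqcup\dots\sqcup U_T$ and $R=R_1\sqcup\dots\sqcup R_T$, with every group of size $b$. The remaining vertices are isolated. A pair $(u,v)\in U_g\times R_{g'}$ has *time* $t\in[T]$, where $t\equiv g'-g\pmod T$.

Take the complete $B$-ary tree of depth $h$, with leaves $1,\dots,T$ from left to right. Make the following choices independently:

- For each $u\in U$ and each non-root node $x$, draw a fair bit $a(u,x)$. Call $u$ *alive* at $x$ if all its bits on the path from the root to $x$ equal 1.
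- *Mark* each pair in $U\times R$ with probability $\rho$.

A *candidate* is a marked pair $(u,v)$ such that $u$ is alive at the time of the pair. The stream consists of batches $1,\dots,T$. Batch $t$ lists the candidates of time $t$ in lexicographic order, skipping any candidate with an endpoint that already has degree $\Delta$.

Every such stream is a valid input. So we can fix the algorithm's coins in such a way that the success event $\mathcal S$ has probability at least $1/2$ over the input. The resulting transitions may depend on the pass number and on the position in the stream.

The expected number of candidates is $N^2p\rho=m$. Condition on $(u,v)$ being a candidate. The expected number of other candidates at $v$ is at most $d$. At $u$, it is at most
$$b\rho\sum_{j=0}^h(B/2)^j\le 2d .$$
By Markov's inequality, the candidate is skipped with probability at most $3d/\Delta=3/w$.

The numbers of candidates at different left vertices are independent, and each has second moment at most $3d^2$. So their sum has standard deviation at most $m\sqrt{3/N}$. Writing $E$ for the edge set, we obtain
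$$\mathbb E\big[|E|\,\mathbf 1_{\mathcal S}\big]\ge \frac m2-m\sqrt{3/N}-\frac{3m}w\ge \frac m3. \tag{2}$$
We will show that the left side is $O(m/w)$.

### 2.2 Small memory forces colors to be reserved

*Period $t$* consists of the steps, in all passes, that process batch $t$. The initial steps of a pass belong to period 1, and its final steps belong to period $T$.

Let $\Omega=(U\cup R)\times[C]$. Printing $uv$ with color $c$ *uses* the elements $(u,c)$ and $(v,c)$ of $\Omega$. Let $X_t$ be the set of elements used in periods up to $t$, and let $Y_t$ be the set used in later periods. On $\mathcal S$, no element is used twice, so $X_t\cap Y_t=\emptyset$.

**Lemma 4.** There is $\ell=O(wN)$ with the following property. For every $t$, there are a fixed family $\mathcal D_t$ of at most $2^\ell$ subsets of $\Omega$ and an input-dependent set $D_t\in\mathcal D_t$ such that
$$D_t\cap Y_t=\emptyset\qquad\text{and}\qquad \mathbb E\big[|X_t\setminus D_t|\,\mathbf 1_{\mathcal S}\big]\le|\Omega|/\Delta .$$

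*Proof.* For $t=T$, take $D_T=\Omega$. Now let $t<T$. Give Alice the marks of times at most $t$, and the bits $a(\cdot,x)$ of all nodes $x$ whose subtree contains a leaf at most $t$. Give Bob the remaining random choices. Their inputs are independent.

Alice sends the bits on the path to leaf $t$ and all degrees after batch $t$. Bob can now generate the later batches, and he knows their positions in the stream. The players simulate the algorithm by exchanging memory states. The transcript $\sigma$ has at most
$$hN+2N\lceil\log(\Delta+1)\rceil+2PS=O(wN)$$
bits. Let $\ell$ be this bound plus $\Delta$.

Alice's input and $\sigma$ determine $X_t$. Bob's input and $\sigma$ determine $Y_t$. By the rectangle property of protocols, $X_t$ and $Y_t$ are independent given $\sigma$.

For each possible $\sigma$, draw in advance $\Delta$ independent samples from the law of $X_t$ given $\sigma$. Let $D_t$ be the union of those samples for the actual transcript that are disjoint from $Y_t$. Once the samples are fixed, $D_t$ has at most $2^\ell$ possible values.

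Fix $z\in\Omega$ and condition on $\sigma$ and $Y_t$. Let $q$ be the conditional probability that $z\in X_t$ and $X_t\cap Y_t=\emptyset$. The probability that this happens and $z\notin D_t$ is $q(1-q)^\Delta\le1/\Delta$. Sum over $z$, and fix samples that do at least as well as the average. ∎

For a node $x$, write $D_x=D_t$, where $t$ is the last leaf under $x$. Define *reserved sets* $K_x$ from the top down. Put $K_{\rm root}=\Omega$. Place each $z\in K_x$ in $K_y$ for the first child $y$ of $x$ with $z\in D_y$, if there is one. These sets have three properties.

- **(K1)** The sets $K_x$ at any one depth are pairwise disjoint.
- **(K2)** The tuple of sets at depth $i$ belongs to a fixed list of at most $2^{\ell B^i}$ tuples, each satisfying (K1). This holds because the tuple is determined by $B^i$ of the sets $D_t$.
- **(K3)** An element $z$ used in period $t$ lies in $K_t$, unless $z\in\bigcup_{t'}(X_{t'}\setminus D_{t'})$. Indeed, outside this union we have $z\in D_{t'}$ exactly when $t'\ge t$.

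### 2.3 The nested game

Define
$$G(g,x,c)=\{u\in U_g:\ u\text{ is alive at }x\text{ and }(u,c)\in K_x\}.$$
Call this set *large* if it has at least $\gamma b$ elements.

**Lemma 5.** One can declare an input-dependent set of pairs $(g,t)\in[T]^2$ *exceptional*, with expected density $O(2^{-h})$, so that for every input
$$\sum_{(g,t)\text{ not exceptional}}\ \ \sum_{c:\ G(g,t,c)\text{ large}}|G(g,t,c)|^2\ \le\ 0.4^h\,TCb^2 .$$

*Proof.* Let $x$ have depth $i<h$, and let $J$ be a set of one or two children of $x$. Call $(g,J)$ *biased* if, for some large $G(g,x,c)$, more than a $1.01-2^{-|J|}$ fraction of its members $u$ have $a(u,y)=1$ for some $y\in J$.

For each $(g,x)$, choose a maximum family of disjoint sets $J$ with $(g,J)$ biased. *Flag* $(g,y)$ for every $y$ in these sets. Declare $(g,t)$ exceptional if $(g,y)$ is flagged for some $y$ on the path from the root to $t$.

*Few pairs are exceptional.* Condition on the bits at depths at most $i$. Replace the reserved sets at depth $i$ by one fixed tuple from the list in (K2). The sets $G(g,x,c)$ at depth $i$ are now fixed, while the bits at depth $i+1$ are still independent and fair.

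Put $\theta=10^{-4}\gamma b\ge10^{-4}\,2^{0.8h}$. By Hoeffding's inequality and a union bound over colors, each $(g,J)$ is biased with probability at most $Ce^{-2\theta}$. These events are mutually independent when the sets $\{g\}\times J$ are disjoint.

There are at most $TB^{i+2}$ pairs $(g,J)$. Let $Z$ be the maximum size of a disjoint family of biased pairs. Summing over all disjoint families gives
$$\mathbb E\,e^{\theta Z}\le(1+Ce^{-\theta})^{TB^{i+2}}\le e,$$
where the last step uses $TB^{i+2}C=2^{O(h^2)}$.

The actual tuple is on the list. By (1), the expected number of flags at depth $i+1$ is therefore at most $2(\ell B^i+1)/\theta$. As a fraction of all $TB^{i+1}$ pairs $(g,y)$ at that depth, this is
$$O\!\left(\frac{\ell}{\gamma NB}\right)=O(w^6\,4^{-h}).$$
Summing over the $h$ depths gives expected density $O(2^{-h})$.

*Each level loses a constant factor.* Fix a large set $G=G(g,x,c)$. The sets $G(g,y,c)$, for children $y$ with $(g,y)$ unflagged, are disjoint subsets of $G$. Write their sizes as $\alpha_1|G|\ge\alpha_2|G|\ge\cdots$, padding with zeros.

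By maximality, no set of one or two unflagged children is biased. Hence
$$\alpha_1\le0.51,\qquad \alpha_1+\alpha_2\le0.76,\qquad \textstyle\sum_j\alpha_j\le1 .$$
If $\alpha_1\le0.4$, then $\sum_j\alpha_j^2\le0.4$. Otherwise,
$$\sum_j\alpha_j^2\le\alpha_1^2+(0.76-\alpha_1)(1-\alpha_1)\le0.4 .$$
For the last step, the middle expression is convex in $\alpha_1$. It equals $0.376$ at $\alpha_1=0.4$ and $0.3826$ at $\alpha_1=0.51$.

At the root, the sum of squared sizes is $TCb^2$. A large set has a large parent, so induction on the depth completes the proof. ∎

### 2.4 Proof of Theorem 1

In a successful run, consider an edge $(u,v)$ with $u\in U_g$, time $t$ and color $c$. Put it in the first of the following five classes that applies. We show that each class contributes $O(m/w)$ to $\mathbb E[|E|\mathbf 1_{\mathcal S}]$. Note that $TwN\le m/w$, so $T\ell=O(m/w)$.

**Class 1: the edge is printed outside period $t$.** Fix $t$ and all random choices except the marks of time $t$. The output outside period $t$ is determined by the degrees after batch $t$ and the memory at the end of period $t$ in each pass. These take at most $\ell$ bits.

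So the time-$t$ pairs printed outside period $t$ form one of at most $2^\ell$ fixed sets $F$. On $\mathcal S$, every pair of that set is marked. For a fixed $F$, the variable $Z=|F|\cdot\mathbf 1[\text{all of }F\text{ is marked}]$ satisfies $\mathbb E\,2^Z\le2$, since $\rho\le1/2$. By (1), each $t$ contributes $O(\ell)$, for a total of $O(T\ell)$.

**Class 2: $(u,c)\notin K_t$ or $(v,c)\notin K_t$.** No element is used twice. By (K3) and Lemma 4, the contribution is at most $T|\Omega|/\Delta\le2TwN$.

**Class 3: $(g,t)$ is exceptional.** Call a pair $(v,t)\in R\times[T]$ a *slot*. Each slot determines $g$, and each $(g,t)$ corresponds to $b$ slots. The number of candidates in a slot is binomial with mean $d/T\ge1$, so its second moment is at most $2(d/T)^2$.

The expected number of exceptional slots is $O(2^{-h}NT)$. By Cauchy–Schwarz, the contribution is at most
$$\sqrt{O(2^{-h}NT)\cdot NT\cdot2(d/T)^2}=O(2^{-h/2}m).$$

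**Class 4: $G(g,t,c)$ is not large.** Condition on all the bits $a(\cdot,\cdot)$, and fix a tuple $(K_t)_t$ from the list in (K2). Let $F$ be the set of pairs $(u,v)$ for which some color $c$ satisfies the following: $(v,c)\in K_t$, $u\in G(g,t,c)$, and $G(g,t,c)$ is not large. Here $t$ is the time of the pair and $u\in U_g$.

By (K1), each $(v,c)$ determines at most one $t$, and hence at most one $g$. So $|F|\le NC\gamma b$. The number $Z$ of marked pairs in $F$ satisfies $\mathbb E\,e^Z\le e^{2\rho|F|}$.

Every edge in this class is a marked pair of $F$ for the actual tuple. By (1), the contribution is at most
$$T\ell+2\rho NC\gamma b=T\ell+\frac{2mC}{Tw^5}\le T\ell+\frac{4m}{w}.$$

**Class 5: all other edges.** Here $u$ lies in a large set $G(g,t,c)$, and $(g,t)$ is not exceptional. Each element $(u,c)$ is used at most once. So the number of these edges is at most the total size of such sets. By Lemma 5, this is at most
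$$\frac{0.4^h\,TCb^2}{\gamma b}=0.8^h\,w^5NC\le0.8^h\,w^7m\le\frac mw .$$
The last step uses $w^8=2^{0.32h}\le1.25^h$.

The five contributions sum to $O(m/w)$. This contradicts (2) for large $\Delta$. ∎

## 3. A matching semi-streaming algorithm

We prove Theorem 2. Let $\beta=\lceil\sqrt{\log\Delta}\,\rceil$, and let $\kappa$ be a sufficiently large integer constant. Read the stream in batches of $M=\lceil n/2^{\kappa\beta}\rceil$ edges, numbered $t=0,1,\dots$. Put $L=\lceil\log\Delta\rceil+\kappa\beta$. There are at most $2^L$ batches, and we identify $t$ with its binary expansion in $\mathbb F_2^L$.

In each batch, every vertex with an edge will choose a linear map from a small family. Among the batches in which the vertex chooses that map, the image of $t$ will identify $t$. The kernel will be almost as large as the vertex's degree in the batch.

The bookkeeping in §3.1 is a version of the frequency vectors of [6], and random shifts were used in [4, 6, 7]. The main new step is the rule in §3.3, which serves both endpoints of an edge at once. It avoids the loss of the smaller batch degree that leads to the exponent $4/3$ in [6].

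### 3.1 Types

Let $\pi=(e_0,\dots,e_i)$ be a non-increasing sequence of integers greater than $\beta$, and write $|\pi|=\sum_je_j$. The *digit* $t[\pi]\in\mathbb F_2^{e_i}$ consists of bits $|\pi|-e_i,\dots,|\pi|-1$ of $t$, where bit 0 is the least significant.

Each vertex $v$ keeps a set $\Lambda(v,\pi)$ of digits. This set is emptied at the start of every batch whose number is divisible by $2^{|\pi|}$. Only nonempty sets are stored.

A vertex $v$ with degree $d\ge1$ in batch $t$ does the following.

1. Set $e_0=\lceil\log d\rceil$ and $i=0$.
2. While $e_i>\beta$: let $\pi_i=(e_0,\dots,e_i)$, insert $t[\pi_i]$ into $\Lambda(v,\pi_i)$, set $e_{i+1}=\lceil\log|\Lambda(v,\pi_i)|\rceil$, and increase $i$ by one.

Since there are only $2^{e_i}$ digits, $e_{i+1}\le e_i$. The final sequence $\tau=(e_0,\dots,e_k)$, which has $e_k\le\beta$, is the *type* of $v$ in batch $t$. The types and the sets depend only on the stream.

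**Lemma 6.** Always $k\le\beta$ and $|\pi_i|\le\log\Delta+\beta$. There are $2^{O(\beta)}$ possible types and prefixes $\pi_i$. At any time, the sets $\Lambda$ have total size $2^{O(\beta)}M$. The implied constants do not depend on $\kappa$.

*Proof.* We claim that when $v$ reaches $\pi_i$, it has received at least $2^{|\pi_i|-i-1}$ edges in the current aligned block of $2^{|\pi_i|-e_i}$ batches.

For $i=0$, this says $d\ge2^{e_0-1}$. When $v$ reaches $\pi_{i+1}$, the set $\Lambda(v,\pi_i)$ contains at least $2^{e_{i+1}-1}$ digits. By induction, each certifies $2^{|\pi_i|-i-1}$ edges in a different sub-block of the current block of $2^{|\pi_i|}$ batches. This proves the claim.

It follows that
$$(i+1)\beta\le|\pi_i|-i-1\le\log\Delta,$$
which gives the first two bounds. In particular, every digit lies within the $L$ bits of $t$.

Each $\pi_i$ is a partition of an integer at most $\log\Delta+\beta$. By the classical bound, an integer $s$ has $2^{O(\sqrt s)}$ partitions. The last entry of a type has $\beta+1$ possible values. This gives the stated counts.

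Finally, a block of $2^{|\pi_i|}$ batches contains at most $2M\cdot2^{|\pi_i|}$ edge endpoints. The claim therefore gives $\sum_v|\Lambda(v,\pi_i)|\le2^{i+2}M$. Sum this over all prefixes. ∎

### 3.2 Labels

Let $J=\Theta(2^\beta\log n)$. For each type $\tau=(e_0,\dots,e_k)$, each $j\in[J]$ and each $i<k$, draw an independent uniformly random linear map
$$H_{\tau,j,i}:\mathbb F_2^{e_i}\to\mathbb F_2^{e_{i+1}+1}.$$

A *label* is a pair $\lambda=(\tau,j)$. It defines a linear map $A_\lambda$ on $\mathbb F_2^L$. This map replaces each digit $t[\pi_i]$, for $i<k$, by its image under $H_{\tau,j,i}$, and keeps all the higher bits. Its output has $L-e_0+e_k+k$ bits, so
$$\dim\ker A_\lambda\ge e_0-2\beta. \tag{3}$$

Suppose $v$ has type $\tau$ in batch $t$. Call $j$ *good* if, for every $i<k$, the map $H_{\tau,j,i}$ separates $t[\pi_i]$ from all other elements of $\Lambda(v,\pi_i)$.

There are at most $2^{e_{i+1}}$ such elements, so each of these $k$ independent conditions holds with probability at least $1/2$. Thus each $j$ is good with probability at least $2^{-\beta}$, independently of the others. With high probability, a good $j$ exists for every $v$ and $t$. The vertex takes the label $(\tau,j)$ with the first good $j$.

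**Lemma 7.** If $v$ has the same label $\lambda$ in batches $t'<t$, then $A_\lambda t'\ne A_\lambda t$.

*Proof.* If $t$ and $t'$ differ in the retained higher bits, we are done. Otherwise, let $i$ be the largest index with $t'[\pi_i]\ne t[\pi_i]$. Both batches lie in the same aligned block of length $2^{|\pi_i|}$. So $t'[\pi_i]$ is still in $\Lambda(v,\pi_i)$ at time $t$. Since $j$ is good, the two digits have different images. ∎

### 3.3 Coloring

Let $f:[n]\to\mathbb F_2^L$ be a $K$-wise independent uniform hash function, independent of the maps above, with $K=\Theta(\log n)$. For each label $\lambda$, fix a linear projection $\Pi_\lambda$ onto $\ker A_\lambda$.

Consider an edge of batch $t$. Let $\iota$ be the first bit position at which the names of its endpoints differ. Let $u$ be the endpoint with a 0 in that position, and let $v$ be the other endpoint. Let $\lambda$ and $\mu$ be their respective labels. The *class* of the edge is
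$$\big(\iota,\ \lambda,\ \mu,\ z\big),\qquad z=t+\Pi_\mu f(u)+\Pi_\lambda f(v).$$

**Lemma 8.** With high probability, the edges of any one class at any one vertex lie in a single batch, and there are fewer than $Q=2\cdot4^\beta+K$ of them.

*Proof.* Fix a class and a vertex. The position $\iota$ determines whether the vertex plays the role of $u$ or of $v$. By symmetry, suppose it is $u$. Since $A_\lambda\Pi_\lambda=0$, we have
$$A_\lambda t=A_\lambda\big(z+\Pi_\mu f(u)\big).$$
By Lemma 7, this determines $t$. It then also determines $\Pi_\lambda f(v)$.

Now condition on the linear maps, and fix $u$, $t$ and a target value. The vertex $u$ has at most $2^{e_0}$ neighbors in batch $t$, where $e_0$ comes from its label $\lambda$. By (3), for each neighbor $v$, the vector $\Pi_\lambda f(v)$ equals the target with probability at most $4^\beta2^{-e_0}$. Let $X$ count these neighbors. By $K$-wise independence,
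$$\Pr[X\ge Q]\le\frac{\mathbb E\binom XK}{\binom QK}\le\left(\frac{4^\beta}{Q-K}\right)^K=2^{-K}.$$
Take a union bound over the $n^{O(1)}$ choices of $u$, $t$ and the target. ∎

In each batch, greedily color the edges of each class with subcolors from $[2Q]$. Print the pair (class, subcolor) as the color. By Lemma 8, this coloring is proper. The number of colors is at most
$$\lceil\log n\rceil\cdot\big(2^{O(\beta)}J\big)^2\cdot2^L\cdot2Q=\Delta\,2^{O(\beta)}\log^4n .$$

The current batch and the sets $\Lambda$ take $2^{O(\beta)}M\log n$ bits. This is $O(n\log n)$ when $\kappa$ is large enough. The linear maps and $f$ take $2^{O(\beta)}\operatorname{polylog}n=n^{o(1)}$ bits. This proves Theorem 2. ∎

## 4. Nearly $\Delta$ colors in almost linear space

We prove Theorem 3. Choose the following parameters, all powers of two:

- $\delta$, with $\varepsilon/(200\log n)<\delta\le\varepsilon/(100\log n)$;
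- $Q=\Theta(\delta^{-2}\log n)$, with a sufficiently large constant;
- $B=2^{\lceil\sqrt{\log\Delta\,\log Q}\rceil}$, $\Lambda=Q^4$ and $k=B\Lambda$.

Every Chernoff bound below fails with probability $e^{-\Omega(\delta^2Q)}$. This is small enough for a union bound over the $n^{O(1)}$ events involved.

We split the palette into $k$ *pages*. Each edge picks a random page that both of its endpoints permit, as in the two-party protocol of Chang, Dolatabadi and Nguyen [10]. To handle many time blocks, we correlate the permissions through shared random windows. We then recurse.

**Lemma 9.** Consider a stream of at most $n^2$ edges forming a simple graph. Suppose it has at most $\nu$ non-isolated vertices and maximum degree at most $kq$, where $q\ge Q$ is an integer and $k\le n$. Cut the stream into at most $B$ consecutive blocks of at most $\nu\Lambda q$ edges. Using $O(k(\nu+\log n))$ words, one can give each edge a page in $[k]$ on arrival, so that with high probability:

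1. all edges with page $a$ at vertex $v$ lie in one block;
2. there are at most $(1+5\delta)q$ such edges;
3. each block uses at most $10\nu\Lambda$ pairs $(v,a)$.

*Proof.* **Chunks.** When an edge arrives, the *phase* of an endpoint is the least $i\ge0$ such that its degree in the current block, including this edge, is at most $2^i\Lambda q$. There are at most $1+\log B\le\log n$ phases. The *scale* of the edge is the larger of its endpoints' phases.

In each block, and for each pair $(i,j)$, vertex $v$ considers its edges of scale $j$ that arrive while $v$ has phase $i$. It cuts them into consecutive *chunks* of $z_iq$ edges, where $z_i=2^iQ^3$. The last chunk may be incomplete. Each of these chunks has *weight* $z_i$. The chunks depend only on the stream.

Let $d_y(v)$ be the degree of $v$ in block $y$. Its highest phase $i$ in that block satisfies $2^i\Lambda\le\Lambda+2d_y(v)/q$. There is at most one incomplete chunk for each $(i,j)$, and $(2\log n)/Q\le\delta/3$. So the chunks of $v$ in block $y$ have total weight at most
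$$\frac{d_y(v)}q+\frac\delta3\left(\Lambda+\frac{2d_y(v)}q\right). \tag{4}$$
Summed over all blocks, this is at most $(1+\delta)k$.

In one block, $v$ has at most $2^j\Lambda q$ edges of scale $j$, all arriving in phases $i\le j$. So its chunks of scale $j$ in that block have total weight at most $2^{j+1}\Lambda$.

**The algorithm.** For each block $y$ and scale $j$, draw an independent uniformly random *window* $W_{y,j}\subseteq[k]$ of size
$$w_j=\min(k,\ 2^{j+1}\Lambda Q).$$
For each vertex $v$ and page $a$, keep a *load*, initially zero. Also draw an independent *threshold*, uniform among the multiples of $1/k$ in $(0,1+2\delta]$.

When $v$ starts a chunk of weight $z_i$ and scale $j$ in block $y$, it adds $z_i/w_j$ to its load on every page of $W_{y,j}$. This increment is a multiple of $1/k$. The chunk *owns* the pages whose load first reaches its threshold in this step.

An edge belongs to one chunk at each endpoint. It takes a uniformly random page owned by both chunks. At any vertex, each page is owned by at most one chunk, so property 1 holds. We store only the loads, the thresholds, the current chunks' counters and pages, and the current windows. This gives the space bound.

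**The loads stay small.** Fix $v$ and $a$. A chunk of weight $z_i$ adds $z_i/k$ to the load in expectation. So the expected final load is at most $1+\delta$.

The contributions of different windows are independent. Each is either deterministic, when $w_j=k$, or at most $2^{j+1}\Lambda/w_j=1/Q$. By Chernoff's bound, all loads are at most $1+2\delta$ with high probability. Fix windows for which this holds.

A chunk of weight $z_i$ and scale $j$ now owns each page of its window independently, with probability
$$\mu=\frac{z_i}{(1+2\delta)w_j}.$$
Ownership is also independent across vertices.

**Every edge finds a page.** Let $\mu$ and $\mu'$ be the ownership probabilities of the two chunks of an edge of scale $j$. One endpoint has phase $j$. So the number of common pages is binomial with mean
$$w_j\mu\mu'\ge\frac{2^jQ^6}{2\cdot2^{j+1}Q^5}=\frac Q4 .$$
Call the edge *regular* if it has at least $(1-\delta)w_j\mu\mu'$ common pages. With high probability, all edges are regular.

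**Property 2.** Condition on the thresholds of $v$. Fix a chunk of $v$, of weight $z_i$, and a page $a$ that it owns. An edge of this chunk can pick $a$ only if the chunk at its other endpoint also owns $a$. So the probability that the edge is regular and picks $a$ is at most
$$\frac{\mu'}{(1-\delta)w_j\mu\mu'}=\frac{1+2\delta}{(1-\delta)z_i}\le\frac{1+4\delta}{z_i}.$$
These events are independent, because the graph is simple and the other endpoints are distinct. The chunk has at most $z_iq$ edges, and $q\ge Q$. Chernoff's bound gives property 2.

**Property 3.** With high probability, every chunk owns at most twice its weight in pages. By (4), the total weight in block $y$ is at most
$$\sum_v\big(2d_y(v)/q+\Lambda\big)\le5\nu\Lambda .$$
This gives property 3. ∎

*Proof of Theorem 3.* Define a recursive algorithm with a vertex bound $\nu$ and a degree bound $D$. Initially $(\nu,D)=(n,\Delta)$.

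If $D<kQ$, store the graph. When its stream ends, color it with $D+1$ colors by Vizing's theorem.

Otherwise, apply Lemma 9 with $q=\lceil D/k\rceil$. For each block, start a recursive instance with fresh randomness and parameters
$$\nu'=10\nu\Lambda,\qquad D'=\lfloor(1+5\delta)q\rfloor\le(1+7\delta)D/k .$$
Pass an edge $uv$ with page $a$ to this instance as an edge between $(u,a)$ and $(v,a)$. The resulting graph is simple, and properties 2 and 3 show that it meets the bounds $D'$ and $\nu'$. The color of $uv$ is the pair consisting of $a$ and its recursive color.

By property 1, two adjacent edges with the same page go to the same instance. They are adjacent there, so the coloring is proper.

Each level reduces $D$ by a factor of at least $B$. So the recursion depth $r$ satisfies
$$r\le\frac{\log\Delta}{\log B}\le\sqrt{\frac{\log\Delta}{\log Q}}.$$
If $r=0$, we use $\Delta+1\le\lceil(1+\varepsilon)\Delta\rceil$ colors. Otherwise, the final degree bound $D_r$ is at least $Q$, and the number of colors is
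$$k^r(D_r+1)\le(1+7\delta)^{r+1}\Delta\le(1+\varepsilon)\Delta .$$

Only one instance at each depth is active at any time. Vertex names $(v,a_1,\dots,a_r)$ have $O(\log n)$ bits, since $k^r\le2\Delta$. The total space, in bits, is therefore
$$O\big(n\,(10Q^4)^r\,kQ\log n\big)=n\,2^{O(\sqrt{\log\Delta\,\log Q})}\,Q^{O(1)} .$$
Since $Q=\xi^{O(1)}$, the theorem follows. ∎
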